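\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Random groups and finite-dimensional CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a random group at density $d<1/2$ fixes a point in every isometric action on a complete CAT(0) space of dimension less than $\frac{1}{1-2d}-2$. The same holds for its subgroups of finite index.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

There are two standard ways to choose a finitely presented group at random. In the model of Arzhantseva and Ol'shanskii~\cite{AO} the numbers of generators and relators are fixed and the relators become long. In Gromov's density model~\cite{Gr93} one fixes $k\ge 2$ and $0<d<1$, and imposes $(2k-1)^{d\ell}$ random relators of length $\ell$ on $k$ generators. Kapovich and Schupp~\cite{KS} compared the two models. They showed that many generic properties of the first model persist at low density, and that some of them are lost when the density grows. In this paper we study this question for nonpositive curvature.

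For every $d<1/2$ a random group is non-elementary, torsion-free and hyperbolic, and its presentation complex is aspherical~\cite{Gr93,Oll}. At low density it is also nonpositively curved in the metric sense. For $d<1/12$, as in the Arzhantseva-Ol'shanskii model, it acts geometrically on a $2$-dimensional CAT($-1$) complex~\cite{Br}. For $d<1/6$ it acts geometrically on a CAT(0) cube complex~\cite{OW}, and for $d<1/4$ it still acts on one without a fixed point~\cite{Ash}.

In the opposite direction, random groups have Property (T) for $d>1/3$ by \cite{Z,KK}, and Oppenheim~\cite{Op} recently proved this for all $d>1/4$. They have fixed points on trees~\cite{DGP} and, in versions of the density model, on cube complexes of any fixed dimension~\cite{Mu}. Fixed point theorems for more general CAT(0) spaces, in the triangular and graphical models, go back to ideas of Wang~\cite{Wa} and Gromov~\cite{Gr03} and were proved in \cite{IN,IKN,NS}. These theorems assume that the space has mild singularities, in the sense that expander graphs satisfy a Poincar\'e inequality in it. Kondo~\cite{Ko} showed that this assumption fails already for $2$-dimensional cones. We know of no earlier result that excludes, at any density $d<1/2$, a geometric action of a random group on a CAT(0) $2$-complex.

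Our main result assumes nothing about the space except its dimension. A \emph{Hadamard space} is a complete CAT(0) space, and ``a.a.s.'' means ``with probability tending to $1$ as $\ell\to\infty$''.

\begin{thm}\label{thm:main}
Let $k\ge 2$ and $n\ge 1$, and let
\[
\frac{n+1}{2n+4}<d<\frac12 .
\]
Then a.a.s.\ a random group $G$ at density $d$ has the following property. Every isometric action of a finite index subgroup of $G$ on a Hadamard space of dimension at most $n$ has a fixed point.
\end{thm}

The space need not be locally compact or polyhedral, and the action need not be proper or semisimple. For example, when $d>3/8$ no finite index subgroup of $G$ is the fundamental group of a compact nonpositively curved $2$-complex. In general, any Hadamard space on which $G$ acts without a fixed point has dimension at least $\frac1{1-2d}-2$, although $G$ has geometric dimension $2$.

For smooth spaces and for Bruhat-Tits buildings we obtain a bound on the density that does not depend on the dimension.

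\begin{thm}\label{thm:lin}
Let $k\ge 2$, $1/4<d<1/2$ and $0<c<(d-\frac14)/3$. Then a.a.s.\ the following hold for every finite index subgroup $H$ of a random group at density $d$ and every $N\le (2k-1)^{c\ell}$:
\begin{enumerate}
\item Every isometric action of $H$ on a Hadamard manifold of any dimension, or on a Hilbert space, has a fixed point.
\item Every isometric action of $H$ on the extended Bruhat-Tits building of $GL_N$ over a non-archimedean local field has a fixed point.
\item Every linear representation of $H$ of degree $N$, over any field, has finite image.
\end{enumerate}
\end{thm}

The Hilbert space case of (1) is Oppenheim's theorem, and by \cite{Ash} the constant $1/4$ in (1) is optimal. Kozma and Lubotzky~\cite{KL} proved that a random group at any positive density has no representations of fixed degree with image of order more than two. The point of (3) is that it covers all subgroups of finite index. Such a statement is false for $d<1/6$, where random groups are virtually special and so virtually map onto $\mathbb Z$ \cite{OW,Ag}.

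Hyperbolic groups with fixed points on all $n$-dimensional Hadamard spaces, and finitely generated groups with fixed points in all finite dimensions, were constructed in \cite{ABJ} using finite subgroups. Theorem~\ref{thm:main} gives examples without torsion (see Section~\ref{sect:compare} below):

\begin{cor}\label{cor:tf}\
\begin{enumerate}
\item For every $n$ there is a non-elementary hyperbolic group with a finite $2$-dimensional classifying space, all of whose finite index subgroups have fixed points on all Hadamard spaces of dimension at most $n$.
\item There is an infinite torsion-free $2$-generator group that has a fixed point on every finite-dimensional Hadamard space.
\end{enumerate}
\end{cor}

The proofs have two parts. In Section~\ref{sect:crit} we cut relators into four blocks and show that a fixed point exists if the graphs formed by consecutive blocks satisfy a nearly optimal Poincar\'e inequality. The use of four blocks and of the quadrilateral inequality is due to Oppenheim~\cite{Op} in the linear case, and the device of fixing the end letters of the blocks comes from~\cite{KK}. We use blocks of unequal lengths, and we compare the energies of two opposite blocks in place of Oppenheim's computation with harmonic cocycles.

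In Section~\ref{sect:fd} we prove the Poincar\'e inequality in dimension $n$. It cannot be deduced from a spectral gap, and we use a counting argument. By Helly's theorem, the position of a point relative to a finite set $U$ is controlled by $n$ points of $U$, just as a linear program is controlled by a basis~\cite{SW}. Hence a configuration of points has a description much shorter than the list of relators, and cannot be correlated with that list. Helly's theorem is used for fixed point problems in a different way in~\cite{Fa}.

\section{Gromov's density model and corner graphs}\label{sect:model}

\begin{notation}
Fix $k\ge 2$, let $F=F(a_1,\dots,a_k)$, and put $q=2k-1$, $a=a_1$, $b=a_2$. Let $\Omega_i$ be the set of reduced words of length $i$ that begin and end with $a$. Then $q^{i-3}\le|\Omega_i|\le q^i$ for $i\ge 3$, and any concatenation of such words is cyclically reduced. We write $\E$ for the average over a finite set or list.
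\end{notation}

\begin{defn}[Random groups]
A \emph{random group at density $d$} is the quotient $G$ of $F$ by $\lfloor q^{d\ell}\rfloor$ relators chosen independently and uniformly among the cyclically reduced words of length $\ell$.
\end{defn}

A \emph{graph} between finite sets $U$ and $V$ is a list $\cE$ of pairs $(u,v)\in U\times V$, with repetitions allowed. We write $\E_\cE$ for the average over this list, while $\E_u$, $\E_v$ and $\E_{u,v}$ are uniform averages over $U$, $V$ and $U\times V$. The graph is \emph{$\eps$-regular} if the degree of every vertex is between $1-\eps$ and $1+\eps$ times the average degree on its side.

By a \emph{random graph} we mean a list of $m$ independent uniform elements of $U\times V$. Here $U,V,m$ depend on $\ell$, and we require $m\le q^\ell$ and $|U|,|V|\le mq^{-\beta\ell}$ for some fixed $\beta>0$ and all large $\ell$.

\begin{lem}\label{lem:graph}
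Fix $0<\eps<1/2$. A random graph $\cE$ a.a.s.\ has the following properties.
\begin{enumerate}
\item It is $\eps$-regular.
\item For all maps $f$ and $g$ from $U$ and $V$ to a real Hilbert space,
\[
\bigl|\E_\cE\langle f(u),g(v)\rangle-\langle\E_uf,\E_vg\rangle\bigr|\le\eps\,(\E_u\|f\|^2)^{1/2}(\E_v\|g\|^2)^{1/2}.
\]
\item We have $\E_\cE h\le \E_{u,v}h+\eps$ for all $h\in\cH$. Here $\cH$ is any family of functions $U\times V\to[-2\eps^{-2},2\eps^{-2}]$, chosen independently of $\cE$, with $\log|\cH|=o(m)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Chernoff's inequality. For (3), Hoeffding's inequality bounds the probability of failure by $|\cH|\exp(-\eps^6m/8)$.

For (2), let $S=\max(|U|,|V|)$. To each pair $(u,v)$ of $\cE$ associate the $U\times V$ matrix with entry $\sqrt{|U||V|}$ in position $(u,v)$ and zeros elsewhere, and subtract the expected value. The resulting $m$ matrices are independent, have norm at most $2S$, and have total variance at most $mS$. By the matrix Bernstein inequality \cite[Theorem~1.6]{Tr}, their average has norm at most $\eps$ except with probability $2S\exp(-\eps^2m/4S)\to0$. This gives (2) for real-valued maps. The general case follows by summing over coordinates.
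\end{proof}

\begin{defn}[Blocks and corner graphs]\label{defn:shape}
Let $\theta>0$. A \emph{$\theta$-shape} is a decomposition $\ell=\ell_1+\ell_2+\ell_3+\ell_4$ such that all $\ell_i\ge 4$, the numbers $\ell_1,\ell_2,\ell_3$ are even, and $j:=\ell_1-\ell_3\ge\max(10,\theta\ell)$. Put
\[
W_1=\Omega_{\ell_3}\Omega_j,\qquad W_2=\Omega_{\ell_2},\qquad W_3=\Omega_{\ell_3},\qquad W_4=\Omega_{\ell_4}.
\]
Let $\cR$ be the list of those relators of $G$ that have the form $w_1w_2w_3w_4$ with $w_i\in W_i$. Indices are read modulo $4$. The \emph{$i$-th corner graph} is the list of the pairs of blocks $w_{i-1},w_i$ of the relators in $\cR$. We view it as a graph between $U$ and $V$, where \emph{$U$ is the one of $W_{i-1},W_i$ with odd index} and $V$ is the other one.
\end{defn}

The set $W_1W_2W_3W_4$ contains a proportion of all cyclically reduced words of length $\ell$ that is bounded away from $0$. So a.a.s.\ the length $m$ of $\cR$ is at least a positive constant times $q^{d\ell}$. Conditioned on $m$, the members of $\cR$ are independent and uniform in $W_1W_2W_3W_4$. Thus, if $\max_i\ell_i/\ell$ is bounded by a constant less than $d$, we may treat each of the four corner graphs as a random graph with $m$ of order $q^{d\ell}$.

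\section{Hadamard spaces}\label{sect:had}

We recall some standard facts about a Hadamard space $Y$; see \cite{BH,St}. We write $\rho$ for the metric, keeping $d$ for the density. If $x_\tau$ is the point at fraction $\tau$ of the geodesic from $x_0$ to $x_1$, then for every $p\in Y$
\begin{equation}\label{eq:cat}
\rho(p,x_\tau)^2\le(1-\tau)\rho(p,x_0)^2+\tau\rho(p,x_1)^2-\tau(1-\tau)\rho(x_0,x_1)^2.
\end{equation}
The distance between two geodesics is a convex function of $\tau$. A nonempty closed convex set contains a unique point nearest to any given point. Any four points satisfy the \emph{quadrilateral inequality}
\begin{equation}\label{eq:quad}
\rho(x_1,x_3)^2+\rho(x_2,x_4)^2\le\sum_{i\bmod 4}\rho(x_i,x_{i+1})^2.
\end{equation}
A finite family of points $(P_u)$ has a \emph{barycenter} $o$, the unique minimum point of $x\mapsto\E_u\rho(x,P_u)^2$. For all $x\in Y$ we have
\begin{equation}\label{eq:var}
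\E_u\rho(x,P_u)^2\ge \rho(x,o)^2+\E_u\rho(o,P_u)^2.
\end{equation}

The \emph{dimension} of $Y$ is the supremum of the covering dimensions of its compact subsets. It equals Kleiner's geometric dimension~\cite{Kl}. We use it only through Helly's theorem.

\begin{prop}\cite{Kl,Iv}\label{prop:helly}
Let $Y$ be a Hadamard space of dimension at most $n$. If finitely many convex subsets of $Y$ have empty intersection, then some $n+1$ or fewer of them have empty intersection.
\end{prop}

\begin{defn}[Expanders]\label{defn:exp}
A graph $\cE$ between $U$ and $V$ is an \emph{$\eps$-expander for $Y$} if for all maps $P:U\to Y$ and $Q:V\to Y$ we have
\[
\E_\cE\,\rho(P_u,Q_v)^2\ge(1-\eps)\bigl(\E_u\rho(o,P_u)^2+\E_v\rho(o,Q_v)^2\bigr),
\]
where $o$ is the barycenter of $(P_u)_{u\in U}$.
\end{defn}

Barycenters in an $\ell^2$-product are computed coordinatewise. Hence an $\eps$-expander for $Y$ is an $\eps$-expander for every finite power of $Y$.

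\section{A fixed point criterion}\label{sect:crit}

In this section there is no randomness in the presentation, and $C$ denotes constants that depend only on $k$ and $\theta$. Suppose that $F$ acts on $Y$ by isometries. For a random word $w$ and $x\in Y$ put
\[
\|w\|_x=(\E\,\rho(x,wx)^2)^{1/2}.
\]
Then $\|w^{-1}\|_x=\|w\|_x$ and $\|w\|_{x'}\le\|w\|_x+2\rho(x,x')$. Also $\|ww'\|_x\le\|w\|_x+\|w'\|_x$, whether or not $w$ and $w'$ are independent. Let $F^+$ be the subgroup of words of even length.

\begin{lem}\label{lem:disp}
Let $j$ be even with $\max(10,\theta\ell)\le j\le\ell$. Let $x,p\in Y$ and put $\sigma^2=\E_{u\in\Omega_j}\rho(p,ux)^2$. If $w$ is a uniformly random reduced word of a given even length $L\le\ell$, then $\|w\|_x\le C\sigma$.
\end{lem}

\begin{proof}
Call a reduced word \emph{special} if it begins with $a^{-1}$, ends with $a$, and has length $2i$ with $4\le 2i\le j+4$. Let $g$ be a uniformly random special word of length $2i$. Write $g=s^{-1}s'$ with $|s|=|s'|=i$, so that both $s$ and $s'$ end with $a$. Given $g$, choose $t$ uniformly among the reduced words of length $j-i$ that begin with $a$ and make both $ts$ and $ts'$ reduced. There are at least $q^{j-i-2}$ such words, because at most three of the $2k\ge4$ letters are forbidden in the last position. There are at least $q^{2i-3}$ special words of length $2i$. So each of $ts$ and $ts'$ equals a given element of $\Omega_j$ with probability at most $q^{5-j}\le q^5/|\Omega_j|$. Since
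\[
\rho(x,gx)=\rho(tsx,ts'x)\le\rho(tsx,p)+\rho(p,ts'x),
\]
we get $\|g\|_x\le C\sigma$.

In particular, every special word of length $4$ or $6$ moves $x$ by at most $C\sigma$. We claim that these words generate $F^+$. They are the conjugates by $a$ of the reduced words of length $2$ or $4$ that do not begin with $a$ and do not end with $a^{-1}$. The subgroup generated by the latter words contains $\alpha^{-1}\beta$ for all letters $\alpha,\beta\ne a^{-1}$. It contains $a^{-1}b^{-1}$ and $a^{-1}b^{-1}a^2$, and hence $a^2$. So it contains $\alpha^{-1}\beta$ for all letters $\alpha,\beta$, and it equals $F^+$. As $F^+$ is normal, the claim follows. Thus every word of length $2$ moves $x$ by at most $C\sigma$.

Any reduced word of even length at most $j$ can be made special by adding two letters at each end. This operation is injective, and its image contains a proportion at least $1/C$ of the special words of the resulting length. This proves the lemma for $L\le j$. A longer word is a product of at most $C$ subwords of even length at most $j$, each of which is uniformly distributed.
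\end{proof}

\begin{prop}\label{prop:crit}
For all $k\ge2$ and $\theta>0$ there is $\eps>0$ with the following property. Suppose that for some $\theta$-shape the four corner graphs of $G$ are $\eps$-regular and are $\eps$-expanders for a Hadamard space $Y$. Then every isometric action of a finite index subgroup of $G$ on $Y$ has a fixed point.
\end{prop}

\begin{proof}
An action of a subgroup $H$ of index $r$ on $Y$ induces an action of $G$ on $Y^r$, and a fixed point of $G$ yields a fixed point of $H$. The hypothesis passes to $Y^r$, so it suffices to consider an action of $G$ itself.

For $y=(y_1,y_2,y_3,y_4)\in Y^4$ define
\[
e_i(y)=\E_{w\in W_i}\,\rho(y_i,wy_{i+1})^2,\qquad e(y)=\sum_ie_i(y).
\]
By Ekeland's variational principle~\cite{Ek}, applied to the continuous function $\sqrt e$ on the complete space $Y^4$, there is $y$ such that
\[
\sqrt{e(y')}\ge\sqrt{e(y)}-\eps\rho(y,y')\quad\text{for all }y'\in Y^4.
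\]
Write $e_i=e_i(y)$. Let $p$ be the barycenter of $(uy_2)_{u\in\Omega_j}$ and put $\sigma^2=\E_u\rho(p,uy_2)^2$. Put
\[
f(x,x')=\E_{w\in W_3}\,\rho(x,wx')^2,
\]
so that $f(y_3,y_4)=e_3$. A uniform element of $W_1$ is a product $wu$ with $w\in W_3$ and $u\in\Omega_j$ independent and uniform. So \eqref{eq:var} gives
\begin{equation}\label{eq:split}
e_1=\E_w\E_u\,\rho(w^{-1}y_1,uy_2)^2\ge f(y_1,p)+\sigma^2.
\end{equation}

If $e(y)=0$ then $\sigma=0$, and $F^+$ fixes $y_2$ by Lemma~\ref{lem:disp}. Then the orbit of $y_2$ has at most two points, and their midpoint is fixed by $G$. So we assume $e(y)>0$ and derive a contradiction. After rescaling the metric we have $e(y)=1$ and
\begin{equation}\label{eq:ek}
e(y')\ge1-2\eps\rho(y,y')\quad\text{for all }y'\in Y^4.
\end{equation}

\smallskip\noindent\emph{Step 1: opposite blocks have nearly equal energy.}
Consider the two families of points $(w^{-1}y_{i-1})_{w\in W_{i-1}}$ and $(wy_{i+1})_{w\in W_i}$. Let $\Phi_i(x)$ be the sum of the mean square distances from $x$ to these two families. Then $\Phi_i(y_i)=e_{i-1}+e_i$, and replacing $y_i$ by $x$ changes $e$ by $\Phi_i(x)-\Phi_i(y_i)$. Let $o_i$ be the barycenter of the family indexed by $W_1$ or $W_3$, and put $\delta_i=\rho(o_i,y_i)$. By \eqref{eq:var} we have $\delta_i\le1$. If $x$ is the midpoint of $o_i$ and $y_i$, then \eqref{eq:ek} and \eqref{eq:cat} give
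\[
\Phi_i(y_i)-\eps\le\Phi_i(x)\le\tfrac12\Phi_i(o_i)+\tfrac12\Phi_i(y_i)-\tfrac12\delta_i^2.
\]
Hence $\Phi_i(o_i)\ge e_{i-1}+e_i+\delta_i^2-2\eps$. Since the $i$-th corner graph is an $\eps$-expander,
\begin{equation}\label{eq:diag}
D_i:=\E_\cR\,\rho(w_{i-1}^{-1}y_{i-1},w_iy_{i+1})^2\ge e_{i-1}+e_i+\delta_i^2-4\eps.
\end{equation}

A relator $w_1w_2w_3w_4$ determines a quadrilateral with vertices
\[
y_1,\qquad w_1y_2,\qquad w_1w_2y_3,\qquad w_1w_2w_3y_4.
\]
Its sides have lengths $\rho(y_i,w_iy_{i+1})$. The mean square lengths of its two diagonals are $D_1=D_3$ and $D_2=D_4$. By \eqref{eq:quad} and $\eps$-regularity, $D_1+D_2\le1+\eps$. Adding \eqref{eq:diag} over all four indices, and then over $i=1,2$ only, we obtain
\begin{equation}\label{eq:tight}
\sum_i\delta_i^2\le18\eps\qquad\text{and}\qquad e_1\le e_3+9\eps.
\end{equation}

\smallskip\noindent\emph{Step 2: the points $y_1,\dots,y_4,p$ are at distance at most $C$ from each other.}
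Each of $W_1,W_2,W_3,\Omega_j$ contains a proportion at least $1/C$ of the reduced words of some even length. By Lemma~\ref{lem:disp},
\begin{equation}\label{eq:disp}
\|w\|_{y_2}\le C\sigma\quad\text{for $w$ uniform in any of these four sets.}
\end{equation}
Also $\sigma\le1$ by \eqref{eq:split}. Let $w_i\in W_i$ and $u\in\Omega_j$ be uniform. The triangle inequality gives, in turn,
\begin{align*}
\rho(y_1,y_2)&\le\sqrt{e_1}+\|w_1\|_{y_2}\le C, &\rho(y_2,y_3)&\le\sqrt{e_2}+\|w_2\|_{y_2}\le C,\\
\rho(y_3,y_4)&\le\sqrt{e_3}+\|w_3\|_{y_3}\le C, &\rho(p,y_2)&\le\sigma+\|u\|_{y_2}\le C.
\end{align*}

\smallskip\noindent\emph{Step 3: $\sigma$ is small.}
The point $o_3$ minimizes $f(\cdot,y_4)$, and $o_4$ minimizes $f(y_3,\cdot)$. The function $\sqrt f$ is $1$-Lipschitz in each variable. By \eqref{eq:tight} it follows that
\[
f(x,y_4)\ge e_3-9\sqrt\eps\quad\text{and}\quad f(y_3,x)\ge e_3-9\sqrt\eps\qquad\text{for all }x\in Y.
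\]
Put $\tau=\eps^{1/4}$. Let $x$ and $x'$ be the points at fraction $\tau$ of the geodesics from $y_3$ to $y_1$ and from $y_4$ to $p$, respectively. Apply \eqref{eq:quad} to $y_3,x,wx',wy_4$ and average over $w\in W_3$. By Step 2,
\[
f(x,x')\ge f(x,y_4)+f(y_3,x')-e_3-C\tau^2\ge e_3-C\sqrt\eps.
\]
On the other hand, $f(x,x')\le(1-\tau)e_3+\tau f(y_1,p)$ by convexity. Thus $f(y_1,p)\ge e_3-C\eps^{1/4}$. Now \eqref{eq:split} and \eqref{eq:tight} give $\sigma^2\le C\eps^{1/4}$.

\smallskip\noindent\emph{Step 4: a configuration with small energy.}
Let $y'=(y_2,y_2,y_2,y_2)$. By \eqref{eq:disp} we have $e_i(y')\le C\sigma^2$ for $i=1,2,3$. For each relator in $\cR$ we have $w_4=(w_1w_2w_3)^{-1}$ in $G$, so $\eps$-regularity gives $e_4(y')\le C\sigma^2$ as well. By Step 2, $\rho(y,y')\le C$. Therefore \eqref{eq:ek} and Step 3 yield
\[
1-C\eps\le e(y')\le C\eps^{1/4}.
\]
This is false when $\eps$ is small in terms of $k$ and $\theta$.
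\end{proof}

\section{Random graphs and finite-dimensional spaces}\label{sect:fd}

Fix $0<\eps<1/2$. A \emph{configuration} in $Y$ is a pair of maps $P:U\to Y$ and $Q:V\to Y$. Let $o$ be the barycenter of $P$ and write $|x|=\rho(o,x)$. The inequality of Definition~\ref{defn:exp} is homogeneous. So we ignore the trivial case where all the points coincide, and rescale the metric so that
\[
\E_u|P_u|^2+\E_v|Q_v|^2=1.
\]
Put
\[
K(u,v)=\tfrac12\bigl(|P_u|^2+|Q_v|^2-\rho(P_u,Q_v)^2\bigr).
\]
The triangle inequality gives $|K(u,v)|\le|P_u||Q_v|$. Let $U_0$ and $V_0$ be the sets where $|P_u|\le1/\eps$ and $|Q_v|\le1/\eps$, respectively. Then
\begin{equation}\label{eq:tail}
\E_u\bigl(|P_u|1_{u\notin U_0}\bigr)\le\eps,\qquad\E_v\bigl(|Q_v|1_{v\notin V_0}\bigr)\le\eps.
\end{equation}
We say that $h:U\times V\to[-2\eps^{-2},2\eps^{-2}]$ \emph{dominates} the configuration if $h\ge K$ on $U_0\times V_0$, $h=0$ elsewhere, and $\E_{u,v}h\le5\eps$.

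\begin{lem}\label{lem:dom}
Let $\cE$ be a random graph. Let $\mathcal Y$ be a class of Hadamard spaces, possibly depending on $\ell$. Suppose there is a family $\cH$, depending only on $U$, $V$, $\eps$ and $\mathcal Y$, such that $\log|\cH|=o(m)$ and every configuration in every $Y\in\mathcal Y$ is dominated by some $h\in\cH$. Then a.a.s.\ $\cE$ is a $21\eps$-expander for all $Y\in\mathcal Y$ simultaneously.
\end{lem}

\begin{proof}
Assume the conclusions of Lemma~\ref{lem:graph}. By part (3), the pairs in $U_0\times V_0$ contribute at most $6\eps$ to $\E_\cE K$. By part (2) and \eqref{eq:tail}, the pairs with $u\notin U_0$ contribute at most $2\eps$ to $\E_\cE|P_u||Q_v|$, and the same holds for the pairs with $v\notin V_0$. So $\E_\cE K\le10\eps$. By part (1),
\[
\E_\cE\,\rho(P_u,Q_v)^2=\E_\cE\bigl(|P_u|^2+|Q_v|^2\bigr)-2\E_\cE K\ge1-21\eps.\qedhere
\]
\end{proof}

The next proposition is the key step of the paper.

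\begin{prop}\label{prop:key}
Fix $n\ge1$ and $0<\eps<1/2$. Let $\cE$ be a random graph with $|U|^{n+1}=o(m)$. Then a.a.s.\ $\cE$ is a $21\eps$-expander for every Hadamard space of dimension at most $n$.
\end{prop}

\begin{proof}
We verify the hypothesis of Lemma~\ref{lem:dom}. Consider a configuration in a space $Y$ of dimension at most $n$. Put $\tau=\eps^3$ and
\[
g(u,z)=\frac{|P_u|^2-\rho(P_u,z)^2}{2\tau},\qquad u\in U,\ z\in Y.
\]
Since $o$ is the barycenter of $P$,
\begin{equation}\label{eq:mean}
\E_u\,g(u,z)\le0\quad\text{for every }z\in Y.
\end{equation}
If $v\in V_0$ and $|z|\le\tau|Q_v|$, then the triangle inequality gives
\begin{equation}\label{eq:size}
|g(u,z)|\le\frac{2|P_u||z|+|z|^2}{2\tau}\le|P_u||Q_v|+\eps.
\end{equation}

Let $v\in V_0$, and let $x_v$ be the point at fraction $\tau$ of the geodesic from $o$ to $Q_v$. By \eqref{eq:cat},
\[
g(u,x_v)\ge K(u,v)-\tfrac\tau2|Q_v|^2\ge K(u,v)-\eps.
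\]
For $u\in U_0$ let $\kappa(u,v)$ be the largest integer multiple of $\eps$ not exceeding $K(u,v)-\eps$. All these numbers lie in a set $\Lambda$ that depends only on $\eps$ and is finite. The set
\[
B(u,v)=\{z\in Y: g(u,z)\ge\kappa(u,v)\}
\]
is a closed ball centered at $P_u$, and it contains $x_v$. Let $z_v$ be the point of $\bigcap_{u\in U_0}B(u,v)$ nearest to $o$. Then $|z_v|\le|x_v|=\tau|Q_v|$, and
\begin{equation}\label{eq:above}
K(u,v)\le g(u,z_v)+2\eps\quad\text{for all }u\in U_0.
\end{equation}

We claim that $z_v$ is the point nearest to $o$ in the intersection of at most $n$ of the balls $B(u,v)$. If $z_v=o$ we take no balls. Otherwise, the open ball of radius $|z_v|$ about $o$ and the balls $B(u,v)$ have empty intersection. By Proposition~\ref{prop:helly}, at most $n+1$ of these sets already have empty intersection. The open ball must be among them, since all the others contain $x_v$. The intersection of the remaining ones contains $z_v$ and no point closer to $o$. This proves the claim.

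Thus, for the given configuration, $z_v$ is determined by a \emph{label} consisting of at most $n$ pairs $(u,\kappa)\in U\times\Lambda$. The number of possible labels is at most $A=(|\Lambda||U|+1)^n$.

On $U_0\times V_0$ let $h(u,v)$ be $g(u,z_v)+2\eps$ rounded up to an integer multiple of $\eps$. Put $h=0$ elsewhere. By \eqref{eq:size} we have $|h|\le\eps^{-2}+4\eps\le2\eps^{-2}$, and by \eqref{eq:above} we have $h\ge K$ on $U_0\times V_0$. For $v\in V_0$, the inequalities \eqref{eq:mean}, \eqref{eq:size} and \eqref{eq:tail} give
\[
\E_u\bigl(g(u,z_v)1_{u\in U_0}\bigr)\le\E_u\bigl(|g(u,z_v)|1_{u\notin U_0}\bigr)\le\eps|Q_v|+\eps.
\]
Hence $\E_{u,v}h\le5\eps$, and $h$ dominates the configuration.

Let $\cH$ be the set of all functions $h$ obtained in this way, from all configurations in all spaces of dimension at most $n$. Such a function is determined by three pieces of data:
\begin{itemize}
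\item the subsets $U_0$ and $V_0$;
\item the label of each $v\in V_0$;
\item a table giving the value of $h$ for each $u\in U_0$ and each label that occurs.
\end{itemize}
The table has at most $A|U|$ entries, and each entry takes a number of values bounded in terms of $\eps$. Therefore
\[
\log|\cH|=O\bigl(|U|+|V|+|V|\log A+A|U|\bigr)=O\bigl(\ell|V|+|U|^{n+1}\bigr)=o(m).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\gamma=\frac12-d>0$. The inequality $d>\frac{n+1}{2n+4}$ is equivalent to $(n+1)\gamma<d$. Choose $\theta>0$ with $(n+1)(\gamma+2\theta)<d$. For large $\ell$ there is a $\theta$-shape with
\[
\ell_1=(\gamma+2\theta)\ell+O(1),\qquad\ell_3=\gamma\ell+O(1),\qquad\ell_2,\ell_4=(d-\theta)\ell+O(1).
\]
The four corner graphs are random graphs with $m$ of order $q^{d\ell}$. In each of them $U$ is $W_1$ or $W_3$, so $|U|^{n+1}=o(m)$. Let $\eps$ be given by Proposition~\ref{prop:crit}. By Lemma~\ref{lem:graph} and Proposition~\ref{prop:key}, a.a.s.\ all four graphs are $\eps$-regular and are $\eps$-expanders for every Hadamard space of dimension at most $n$. Proposition~\ref{prop:crit} now gives the theorem.
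\end{proof}

\section{Manifolds, buildings and linear representations}\label{sect:lin}

We keep the notation of Section~\ref{sect:fd}. For $x,x'\in Y$ put
\[
\langle x,x'\rangle=|x||x'|\cos\angle_o(x,x'),
\]
with value $0$ if $x$ or $x'$ equals $o$. The CAT(0) law of cosines, and the first variation formula at the barycenter, give
\begin{equation}\label{eq:angle}
K(u,v)\le\langle P_u,Q_v\rangle,\qquad \E_u\langle P_u,x\rangle\le0\quad\text{for all }x\in Y.
\end{equation}

\begin{prop}\label{prop:mfd}
Fix $0<\eps<1/2$. A random graph is a.a.s.\ a $3\eps$-expander for all Hadamard manifolds and all Hilbert spaces.
\end{prop}

\begin{proof}
This is the standard argument of \cite{Wa,IN}. Here $\langle P_u,Q_v\rangle$ is the inner product of the tangent vectors $\exp_o^{-1}P_u$ and $\exp_o^{-1}Q_v$, and $\E_u\exp_o^{-1}P_u=0$. So $\E_\cE K\le\eps$ by Lemma~\ref{lem:graph}(2). We conclude as in Lemma~\ref{lem:dom}.
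\end{proof}

For buildings we need Nelson's bound on zero patterns over all fields \cite[Theorem~2.1]{Ne}. Let $f_1,\dots,f_T$ be integer polynomials in $M$ variables, of degree at most $N$, with coefficients in $\{0,\pm1\}$. Consider the sets $\{i:f_i(x)\ne0\}$, where $x\in\Bbbk^M$ and $\Bbbk$ ranges over all fields. The theorem states that there are at most $Z$ such sets whenever
\[
Z>\binom{TN+M}{M}\bigl(\log_2(3Z)+TN\log_2(eT)\bigr).
\]
In particular, one may take $Z=(TN+M)^{10M}$.

\begin{prop}\label{prop:bldg}
Fix $0<\eps<1/2$. Let $\cE$ be a random graph, and let $N_0=N_0(\ell)$ satisfy $N_0^3\,\ell\,(|U|+|V|)=o(m)$. Then a.a.s.\ $\cE$ is a $21\eps$-expander for the extended Bruhat-Tits building of $GL_N$ over every non-archimedean local field, for all $N\le N_0$.
\end{prop}

\begin{proof}
The building $Y$ is the space of norms on an $N$-dimensional vector space. We recall its local structure at a point $o$; see~\cite{BT}. The graded space of the norm $o$ is a direct sum $\bigoplus_i\Bbbk^{N_i}=\Bbbk^N$ over the residue field $\Bbbk$. The tangent cone at $o$ is the product of the cones of real-weighted filtrations of the summands, and any two such filtrations are split by a common basis. Refine the filtrations to complete flags, and concatenate these in a fixed order. In this way each $x\in Y$ determines a complete flag $\phi(x)$ in $\Bbbk^N$ and a vector of weights $\alpha(x)\in\mathbb R^N$, such that $\|\alpha(x)\|=|x|$ and
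\[
\langle x,x'\rangle=\sum_{i=1}^N\alpha_i(x)\,\alpha_{\pi(i)}(x').
\]
Here the permutation $\pi$ is the relative position of $\phi(x)$ and $\phi(x')$.

Fix an $\eps^2$-net in the ball of radius $1/\eps$ in $\mathbb R^N$, with at most $(3/\eps^3)^N$ points. Given a configuration, and $(u,v)\in U_0\times V_0$, replace $\alpha(P_u)$ and $\alpha(Q_v)$ in the last formula by nearest points of the net. Add $2\eps$ and call the result $h(u,v)$. Put $h=0$ outside $U_0\times V_0$. On $U_0\times V_0$ we have
\[
\langle P_u,Q_v\rangle\le h(u,v)\le\langle P_u,Q_v\rangle+4\eps.
\]
By \eqref{eq:angle} and \eqref{eq:tail}, $\E_u(\langle P_u,Q_v\rangle1_{u\in U_0})\le\eps|Q_v|$. So $h$ dominates the configuration.

The function $h$ is determined by $N$, $U_0$, $V_0$, the chosen net points, and the relative positions of the flags $\phi(P_u)$ and $\phi(Q_v)$. Represent each flag by an invertible matrix. The relative position of two flags is determined by the ranks of subsets of their $2N$ columns. These ranks are determined by which $N\times N$ minors of the $N\times2N$ matrix vanish. Apply Nelson's bound to all these minors, with $T\le4^N|U||V|$ and $M=N^2(|U|+|V|)$. We find that the logarithm of the number of possible functions $h$, over all fields, is
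\[
O\bigl(N_0^2(N_0+\ell)(|U|+|V|)\bigr)=o(m).
\]
Lemma~\ref{lem:dom} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
Choose $\theta>0$ with $\frac14+\theta+3c<d$, and take a $\theta$-shape with
\[
\ell_1=(\tfrac14+\theta)\ell+O(1),\qquad\ell_3=(\tfrac14-\theta)\ell+O(1),\qquad\ell_2,\ell_4=\tfrac14\ell+O(1).
\]
Propositions~\ref{prop:mfd} and~\ref{prop:bldg} apply to the four corner graphs, with $N_0=q^{c\ell}$. So Proposition~\ref{prop:crit} gives (1) and (2).

Suppose that $H$ has a representation of degree $N$ with infinite image. The group $H$ is finitely generated, so by Schur's theorem the image contains a matrix $g$ of infinite order. Let $\Bbbk$ be the finitely generated field generated by the matrix entries of the image and the eigenvalues of $g$. If some eigenvalue $\lambda$ is not a root of unity, then $\Bbbk$ embeds in a local field in which $|\lambda|\ne1$, by \cite[Lemma~4.1]{Ti}. Otherwise $\Bbbk$ has characteristic $0$ and $g$ is not semisimple, and we embed $\Bbbk$ in $\mathbb C$. In both cases we obtain an unbounded representation of $H$ of degree $N$ over a local field. But $H$ fixes a point of $GL_N(\mathbb C)/U(N)$, or of the extended building, and point stabilizers in these spaces are compact. This contradiction proves (3).
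\end{proof}

\section{Comparing low and high densities}\label{sect:compare}

\begin{proof}[Proof of Corollary~\ref{cor:tf}]
Take $k=2$ and $\frac{n+1}{2n+4}<d<\frac12$. A random group is a.a.s.\ non-elementary torsion-free hyperbolic with an aspherical presentation complex~\cite{Gr93,Oll}. Together with Theorem~\ref{thm:main}, this gives a $2$-generator group $G_n$ as in (1).

Any two non-elementary torsion-free hyperbolic groups have a common quotient of the same kind \cite[Theorem~2]{Ol}. Put $H_1=G_1$, and let $H_{n+1}$ be such a quotient of $H_n$ and $G_{n+1}$. Let $H$ be the direct limit of the groups $H_n$. It is generated by two elements. It is torsion-free, because a relation $g^r=1$ in $H$ already holds in some $H_n$. It is nontrivial, because the generators are not both trivial in any $H_n$, and hence it is infinite. Finally, $H$ is a quotient of every $G_n$, which proves (2).
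\end{proof}

\begin{rem}
For a hyperbolic group $G$, let $\nu(G)$ be the least dimension of a Hadamard space on which $G$ acts without a fixed point, with $\nu(G)=\infty$ if there is no such finite-dimensional space. For a random group at density $d$, the results quoted in Section~\ref{intro} and Theorem~\ref{thm:main} give, a.a.s.,
\[
\nu(G)=2\ \text{ for } d<\tfrac1{12},\qquad \nu(G)<\infty\ \text{ for } d<\tfrac14,\qquad \nu(G)\ge\tfrac1{1-2d}-2\ \text{ for } d<\tfrac12.
\]
In the terminology of \cite{KS}, the property $\nu(G)>n$ is therefore $d$-random for all $d$ in an interval that does not depend on $k$. For $n\ge2$ it is not low-density random, and it is not generic in the Arzhantseva-Ol'shanskii model.
\end{rem}

\begin{rem}
The dimension in Theorem~\ref{thm:main} is bounded in terms of $d$, and the degree in Theorem~\ref{thm:lin} is bounded in terms of $\ell$. We have not decided whether random groups at densities above $1/4$ are CAT(0) in some large dimension, or linear in some large degree. Nor do we know whether the bound $\frac{n+1}{2n+4}$ is optimal for any $n\ge2$.
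\end{rem}

\end{document}
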